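\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\ }
\title{Knotted travelling waves for the Gross-Pitaevskii equation\\ in $\R^3$ for small speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every torus knot is the zero set of a finite energy travelling wave of the 3 dimensional Gross-Pitaevskii equation, at every sufficiently small speed. The same holds for the torus links of type $(n,q)$ with $q>n\geq2$. More generally, every symmetric nondegenerate closed braid solving an explicit system of ordinary differential equations gives such waves. The proof is a fixed point argument in which the filaments and the perturbation are found together.
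\end{abstract}

\section{Introduction and statement of the result}

This paper concerns the Gross-Pitaevskii equation
\[ i\partial_t\mathfrak u+\Delta\mathfrak u+(1-|\mathfrak u|^2)\mathfrak u=0,\qquad \mathfrak u:\R_t\times\R^3_X\to\C, \]
which models a superfluid filling the whole space. Its energy is
\[ E(v):=\frac12\int_{\R^3}|\nabla v|^2+\frac14\int_{\R^3}(1-|v|^2)^2 . \]
A travelling wave of speed $c>0$ is a solution $\mathfrak u=v(X_1,X_2,X_3+ct)$. Its profile solves
\[ -ic\,\partial_{X_3}v-\Delta v-(1-|v|^2)v=0. \tag{$\mathrm{TW}_c$} \]
The zeros of $v$ form its vortex filaments. The question whether a knotted vortex can propagate forever without changing shape goes back to Kelvin \cite{Kel}, in the setting of ideal fluids. Our main result answers it positively for the Gross-Pitaevskii equation.

\begin{theorem}\label{th1}
Let $q>n\geq2$ be integers. There exists $c_0(n,q)>0$ such that, for every $0<c<c_0(n,q)$, equation $(\mathrm{TW}_c)$ has a smooth solution $Q_c$ whose zero set is a smooth link isotopic to the torus link $\mathcal T(n,q)$. The differential of $Q_c$ has rank two at every zero, $Q_c\to1$ at infinity, and
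\[ E(Q_c)=(2\pi^2n+o_{c\to0}(1))\frac{|\log c|^2}{c}. \]
\end{theorem}

We have $\mathcal T(n,q)=\mathcal T(q,n)$, and the reflection $X_2\mapsto-X_2$ preserves $(\mathrm{TW}_c)$. Hence every nontrivial torus knot occurs, with either chirality. The trefoil is the case $(n,q)=(2,3)$.

Travelling vortex rings were constructed in \cite{BOS} and \cite{Ch1}, and axisymmetric waves with several coaxial rings in \cite{AHLW}. Finite energy waves exist at all subsonic speeds \cite{Mar}, but that result does not describe their zeros. Helical filaments were obtained in \cite{Ch2}. The closest works to ours are \cite{DDMR1} and \cite{DDMR2}, where several helices wind around each other. These solutions are periodic, so their energy is infinite, and their construction uses a screw symmetry to reduce the problem to the plane. A nontrivial knot has no continuous symmetry.

Knotted zero sets are known on bounded time intervals. See \cite{EPS} for arbitrary knots and their reconnections, and \cite{DJMW} for filaments following a given smooth binormal flow. Torus knots move rigidly in the local induction model \cite{Kida} and in the model of nearly parallel filaments \cite{KTK}, and they have been studied numerically \cite{POB,Rub}. To our knowledge, Theorem \ref{th1} gives the first finite energy travelling waves with a knotted or linked zero set.

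\medskip
We deduce it from a more general statement. A \emph{closed braid} is a family $a=(a_j)_{j\in\mathbb Z/n\mathbb Z}$ of smooth maps $\R\to\C$ such that $a_j(\theta)\neq a_k(\theta)$ for $j\neq k$, and $a_j(\theta+2\pi)=a_{\varpi(j)}(\theta)$ for some permutation $\varpi$. A \emph{variation} of $a$ is a family $b=(b_j)$ with the same periodicity. Equivalently, it is a complex function on $\Gamma_a:=\{(a_j(\theta),\theta)\}\subset\C\times\R/2\pi\mathbb Z$. Given an integer $q\geq1$, a function of $(x,\theta)$ is \emph{symmetric} if
\begin{equation}\label{sym}
w(x,\theta)=w(x,\theta+2\pi/q)=\overline{w(\bar x,-\theta)} .
\end{equation}
The braid is symmetric if $\Gamma_a$ is invariant under the two maps appearing in \eqref{sym}. In that case \eqref{sym} also defines symmetric variations. The filament system is
\begin{equation}\label{fil}
\mathcal F_j(a):=-a_j''-\operatorname{Re}a_j-2\sum_{k\neq j}\frac{a_j-a_k}{|a_j-a_k|^2}=0 .
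\end{equation}
Without the term $\operatorname{Re}a_j$, which comes from bending the braid into a ring, this is the stationary Klein-Majda-Damodaran system \cite{KMD}. That system was derived from the Ginzburg-Landau energy in \cite{CJ}, and dynamically in \cite{JS}. A symmetric solution of \eqref{fil} is \emph{nondegenerate} if $\mathcal F'(a)b=0$ has no nonzero symmetric solution.

\begin{theorem}\label{th2}
Let $a$ be a symmetric nondegenerate closed braid solving \eqref{fil}. For small $c>0$, define the small numbers $\e,\delta$ by
\[ \delta=|\log\e|^{-1/2},\qquad c=\e/\delta . \]
If $c$ is small enough, $(\mathrm{TW}_c)$ has a smooth solution $Q_c$ whose zero set is
\[ \Big\{\e^{-1}\big((\delta^{-1}+\operatorname{Re}a^c_j(\theta))\cos\theta,\ (\delta^{-1}+\operatorname{Re}a^c_j(\theta))\sin\theta,\ \operatorname{Im}a^c_j(\theta)\big)\Big\}, \]
where $a^c$ is a closed braid with $\|a^c-a\|_{L^\infty}\leq C\delta^{1/8}$. The conclusions of Theorem \ref{th1} on the rank, the limit at infinity and the energy also hold.
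\end{theorem}

The method comes from the construction of planar vortex pairs by Chiron and Pacherie \cite{CP}. As they do, following \cite{DKM}, we perturb a product of vortices additively in the cores and multiplicatively outside, under a compactly supported orthogonality condition. The decisive idea is to differentiate the equation in a direction that leaves the nearest vortex fixed. In \cite{CP} the analogous direction is $\partial_{x_1}+\partial_d$, and it gives the differentiability of the branch. Here the angle $\theta$ replaces the parameter $d$. The corresponding derivative turns an energy estimate on the whole link into an estimate on each cross-section.

The new difficulty is that the approximate kernel is infinite dimensional, since a filament can be displaced at any frequency. Moreover, our approximate solution is only accurate to a power of $|\log\e|^{-1}$. We displace the filaments by a change of variables, in the spirit of the stress tensor and Pohozaev arguments of \cite{BBH,PR}. We then use a norm in which neither the linear nor the nonlinear estimates lose a logarithm.

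Section \ref{s2} sets up the problem and estimates the nonlinear and source terms. The linearized operator is inverted in section \ref{s3}, and Theorem \ref{th2} is proved in section \ref{s4}. Section \ref{s5} constructs nondegenerate torus braids, which gives Theorem \ref{th1}.

\medskip
We write $\langle v,w\rangle:=\operatorname{Re}(v\bar w)$ for the values of functions, summing over components for gradients. Points of the plane are identified with complex numbers. Their scalar product is denoted by a dot, and $y^\perp:=iy$. We fix a smooth radial nonincreasing function $\chi$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$, and set $\chi_s:=\chi(\cdot/s)$. Constants $C$ may depend on the braid and on the number of derivatives taken, but not on $\e$, which is always assumed small.

\section{Reduction to a fixed point problem}\label{s2}

We look for $Q_c(X)=u(\e X)$, where
\begin{equation}\label{eq}
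\mathrm{TW}(u):=-\frac i\delta\partial_{X_3}u-\Delta u-\frac1{\e^2}(1-|u|^2)u=0 .
\end{equation}
In cylindrical coordinates $(r,\theta,X_3)$ we set
\[ x=x_1+ix_2:=(r-\delta^{-1})+iX_3,\qquad m:=\delta r=1+\delta x_1,\qquad d\mu:=\delta\,dX=m\,dx\,d\theta . \]
A \emph{slice} is a half-plane $\{\theta=\mathrm{const}\}$. The gradient in $\R^3$ is $\nabla$, the gradient in a slice is $\nabla_x$, and $|\nabla u|^2=|\nabla_xu|^2+m^{-2}|\delta\partial_\theta u|^2$. The norm $\|\cdot\|_2$ is that of $L^2(d\mu)$ for functions on $\R^3$. For families indexed by $j$, it is that of $L^2(0,2\pi)$, summed over $j$. Sums over $j$ are often implicit.

\subsection{Estimates on the approximate solution}

Let $V(y)=f(|y|)e^{i\arg y}$ be the planar vortex, which solves $\Delta V+(1-|V|^2)V=0$. It is smooth, $f(0)=0$, $f'>0$ on $[0,\infty)$, and $|\partial_s^k(1-f(s))|\leq C(1+s)^{-2-k}$; see \cite{HH}.

Let $\Omega$ be half the solid angle subtended by the horizontal unit circle. Then $e^{i\Omega}$ is axisymmetric, is smooth off the circle and tends to $1$ at infinity. The field $\nabla\Omega$ is the Biot-Savart field of the circle. It is divergence free in $\R^3$, and $\nabla^k\Omega=O(|X|^{-2-k})$ at infinity. We regard $\Omega$ as a function of $\xi=r-1+iX_3$ and choose its sign so that
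\begin{equation}\label{Om}
\Omega(\xi)=\arg\xi+\omega(\xi),\qquad|\nabla^k\omega(\xi)|\leq C|\xi|^{1/2-k}\quad\text{for }|\xi|\leq1/2 .
\end{equation}
This is a weak form of the classical expansion $\omega=O(|\xi|\,|\log|\xi||)$.

Let $a$ be a closed braid. We do not yet assume that it solves \eqref{fil}. Fix $0<\rho<1$ with $|a_j-a_k|>20\rho$ for $j\ne k$. The $j$-th \emph{tube} is $\{|y|\leq4\rho\}$, where $y:=x-a_j(\theta)$, and its \emph{core} is $\{|y|\leq2\e\}$. Set
\[ L:=\delta^{-1/2},\qquad f_\e(y):=1-\chi_\rho(y)\big(1-f(|y|/\e)\big),\qquad h_j(x):=\sum_{k\neq j}\arg(x-a_k). \]
The approximate solution is $U:=e^{i\Theta}\prod_jf_\e(x-a_j)$, where
\begin{equation}\label{Theta}
\Theta:=\chi_L(x)\sum_j\arg(x-a_j)+(1-\chi_L(x))\,n\,\Omega(\delta x)-\sum_j\chi_\delta(x-a_j)\big(h_j(x)-h_j(a_j)\big).
\end{equation}
On $L\leq|x|\leq2L$ we take the branches of the two interpolated phases that are close to $n\arg x$.

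We shall differentiate along the vector field
\[ T:=\partial_\theta+\sum_j\chi_{4\rho}(x-a_j)\,a_j'\cdot\nabla_x+\delta^{-1}\chi(4m)\,\partial_{X_3}. \]
In a tube, $T$ is the derivative in $\theta$ at fixed $y$. The last term prevents $T$ from vanishing on the axis. The flow $\tau_h$ of $T$ sends the slice $\theta$ to the slice $\theta+h$. For $|h|\leq1$, the matrix $D\tau_h$ and its derivatives in $h$ and along $T$ are bounded uniformly in $\e$.

In each tube we define
\[ \kk:=(\chi_\rho-\chi_{2\e})(y)\frac{y^\perp}{|y|^2},\qquad g_0:=1+\frac{\e}{(\e+|y|)^2},\qquad g:=g_0+\frac{\delta}{\e+|y|}, \]
and we extend these functions by $0$. Since $|\log\e|=\delta^{-2}$,
\begin{equation}\label{kint}
\int\kk\otimes\kk\,dy=(\pi\delta^{-2}+O(1))\,\mathrm{Id},\qquad\int\big(g^2+g_0|\kk|\big)\,dy\leq C .
\end{equation}

\begin{lemma}\label{LU}
We have $T|U|=0$ and, for $l,p\geq0$,
\[ |T^{p+1}\Theta|+|\nabla T^{p+1}\Theta|\leq C,\qquad|\nabla^lT^pU|\leq C\e^{-l},\qquad\|T^p\nabla U\|_2\leq C\delta^{-1}. \]
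Outside the tubes, $|U|=1$, $|\nabla U|\leq C$ and $|\partial_\theta U|\leq C\mathbf 1_{|x|\leq2L}$. In a tube, $U=e^{i\tilde h}f_\e(y)e^{i\arg y}$, where $\nabla_xT^p\tilde h$ and $T^{p+1}\tilde h$ are bounded, and $\tilde h$ is independent of $y$ for $|y|\leq\delta$. There,
\begin{equation}\label{g0}
|T^p(\nabla_xU-iU\kk)|+|T^p(\partial_\theta U+i(a_j'\cdot\kk)U)|+\e^{-1}(1-|U|^2)+\e|\kk|^2\leq Cg_0 .
\end{equation}
\end{lemma}

\begin{proof}
In a tube, $\tilde h=h_j-\chi_\delta(h_j-h_j(a_j))$. The factor $h_j-h_j(a_j)=O(|y|)$ compensates for one derivative of $\chi_\delta$. The estimates in the tubes then follow from $Ty=0$, $\partial_\theta=T-a_j'\cdot\nabla_x$ and the decay of $1-f$.

Outside the tubes, we differentiate \eqref{Theta} and use \eqref{Om}. For $|x|\leq1/(2\delta)$ this gives $|T^p\nabla U|\leq C/(1+|x|)$. For $|x|\geq1/(2\delta)$, both $U$ and $T$ are independent of $\e$ when written in the variable $\delta X$. The three regions contribute $O(\delta^{-2})$, $O(|\log\delta|)$ and $O(1)$ to $\|T^p\nabla U\|_2^2$.
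\end{proof}

\subsection{Setup of the proof}

Let $\zeta:=\chi_{\e/2}$. The unknown is a pair $Z=(b,\Phi)$, where $b$ is a variation of class $H^1$ and $\Phi\in H^1_{\rm loc}(\R^3,\C)$ satisfies
\begin{equation}\label{orth}
\int\Phi(a_j(\theta)+y,\theta)\,\zeta(y)\,dy=0\qquad\text{for all }j,\theta .
\end{equation}
This condition excludes the translations of the vortex. Indeed, an integration by parts gives a universal $k_0>0$ such that
\begin{equation}\label{k0}
\int\zeta(y)\,\xi\cdot\nabla[V(y/\e)]\,dy=\e k_0\,\xi\qquad\text{for }\xi\in\R^2=\C .
\end{equation}
With $\eta_j:=\chi_\e(x-a_j)$, we split $\Phi=\phi+iU\psi$ by setting
\begin{equation}\label{split}
\alpha_j(\theta):=\frac{\int\langle\Phi,iU\rangle\zeta\,dy}{\int|U|^2\zeta\,dy},\qquad
\psi:=\sum_j\eta_j\alpha_j+\Big(1-\sum_j\eta_j\Big)\operatorname{Im}\frac\Phi U .
\end{equation}
Outside the cores, $\phi=U\sigma$ with $\sigma$ real. Adding a real multiple of $iU$ to $\Phi$ only adds a constant to $\psi$. We identify pairs that differ in this way.

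Let $\kappa$ be a fixed radial cutoff, equal to $1$ for $|y|\leq2\rho$ and to $0$ for $|y|\geq3\rho$. Put
\[ \kappa_j:=\kappa(x-a_j),\qquad Y:=\sum_j\kappa_jb_j,\qquad\Xi_b(x,\theta):=(x+Y,\theta). \]
For small $b$, we associate with $Z$ the function $u_Z$ defined by
\begin{equation}\label{chart}
u_Z\circ\Xi_b=(U+\phi)e^{i\psi}.
\end{equation}
We now write the action in these variables. Set $J:=\mathrm{Id}+D_xY$, $m_b:=m+\delta Y_1$ and
\begin{align*}
G&:=\nabla_xU+\nabla_x\phi+i(U+\phi)\nabla_x\psi,\\
K&:=\delta\partial_\theta U+\delta\partial_\theta\phi+i(U+\phi)\delta\partial_\theta\psi-\delta\partial_\theta Y\cdot J^{-\top}G,\\
\mathbf p&:=(|U|^2-1)\nabla_x\Theta+\langle i\phi,2\nabla_xU+\nabla_x\phi\rangle+(|U+\phi|^2-1)\nabla_x\psi .
\end{align*}
Then $(\nabla_xu_Z)\circ\Xi_b=e^{i\psi}J^{-\top}G$ and $(\delta\partial_\theta u_Z)\circ\Xi_b=e^{i\psi}K$. We define
\begin{align}
\LL&:=\frac{\det J}{m}\left[m_b\left(\frac{|J^{-\top}G|^2}2+\frac{(1-|U+\phi|^2)^2}{4\e^2}+\frac{(J^{-\top}\mathbf p)_2}{2\delta}\right)+\frac{|K|^2}{2m_b}\right],\label{Lag}\\
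F(Z)&:=\int\LL\,d\mu-\frac{\pi}{2\delta^2}\sum_j\int_0^{2\pi}m(a_j+b_j)^2\,d\theta .\label{F}
\end{align}

\begin{lemma}\label{Laction}
Under changes of $b$ and compactly supported changes of $\Phi$, both of class $C^1$, the change of $F$ is the integral with respect to $\mu$ of the change of
\[ \frac12|\nabla u_Z|^2+\frac{(1-|u_Z|^2)^2}{4\e^2}+\frac1{2\delta}\langle iu_Z,\partial_{X_3}u_Z\rangle, \]
which is the Lagrangian of \eqref{eq}.
\end{lemma}

\begin{proof}
For the first two terms this is a change of variables. For $v=(U+\phi)e^{i\psi}$, expanding gives $\mathbf p=\langle iv,\nabla_xv\rangle-\nabla_x(\Theta+\psi+\langle iU,\phi\rangle)$. The term containing $\mathbf p$ is therefore
\[ \frac1{2\delta}\int\big(\langle iu_Z,\partial_{x_2}u_Z\rangle-\partial_{x_2}\hat\Theta\big)d\mu, \]
where $\hat\Theta$ is a multivalued phase of degree one around each $a_j+b_j$. Up to a quantity that does not change, $-\int\partial_{x_2}\hat\Theta\,dx_2$ is $2\pi$ times the number of $j$ with $\operatorname{Re}(a_j+b_j)>x_1$. Integrating against $m\,dx_1/(2\delta)$ gives $\frac\pi{2\delta^2}\sum m(a_j+b_j)^2$, which cancels with the last term of \eqref{F}.
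\end{proof}

\subsection{Setup of the norms}

The quantities that we measure are
\begin{equation}\label{zb}
\beta:=(b,\delta b'),\qquad z:=(\phi/\e,\ \nabla\phi,\ A),\qquad A:=\nabla\psi-(b'\cdot\kk)\nabla\theta .
\end{equation}
Thus $A_x=\nabla_x\psi$ and $mA_\theta=\delta\partial_\theta\psi-\delta b'\cdot\kk$. The correction $b'\cdot\kk$ is needed because a rapid oscillation of a filament does not move the phase far from it. Let $\HH$ be the real Hilbert space of pairs satisfying \eqref{orth} and
\[ \|Z\|^2:=\|\beta\|_2^2+\|z\|_2^2<\infty . \]
Let $\mathcal E_*$ be the Banach space of those $Z\in\HH$ for which
\[ \|Z\|_*:=\|Z\|+\|\beta'\|_2+\|Tz\|_2+[\e z]<\infty, \]
where
\[ [w]:=\sup|w|+\sup_{0<|X-X'|\leq\e}\e^{1/2}\frac{|w(X)-w(X')|}{|X-X'|^{1/2}} . \]
Sobolev's inequality in $\theta$ gives
\begin{equation}\label{slice}
\sup_\theta\big(|\beta|+\|z(\cdot,\theta)\|_{L^2(|y|\leq4\rho)}\big)\leq C\|Z\|_* .
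\end{equation}

The flow acts on $\HH$ by $\tau_hZ:=(b(\cdot+h),\,e^{i(\Theta-\Theta\circ\tau_h)}\Phi\circ\tau_h)$. This replaces $\psi$ by $\psi\circ\tau_h$, and $A$ by its pullback as a one-form. By Lemma \ref{LU}, for $|h|\leq 1$,
\begin{equation}\label{Mh}
z(\tau_hZ)=M_h\,\big(z(Z)\circ\tau_h\big),\qquad M_0=\mathrm{Id},\qquad|\partial_h^kT^pM_h|\leq C,
\end{equation}
for a matrix field $M_h$. For a linear form $\ell\in\HH'$ we set
\[ \|\ell\|_{**}:=\|\ell\|_{\HH'}+\sup_{0<|h|\leq1}\frac{\|\ell\circ\tau_h-\ell\|_{\HH'}}{|h|}+\inf\,[\e\mathbf f]. \]
The infimum is over the fields $\mathbf f$ such that $\ell(Z)=\int\mathbf f\cdot z\,d\mu$ whenever $b=0$ and $\Phi$ has compact support. By \eqref{Mh},
\begin{equation}\label{rep}
\ell(Z)=\int\mathbf f\cdot z\,d\mu+\int\mathbf t\cdot\beta\,d\theta\quad\Longrightarrow\quad\|\ell\|_{**}\leq C\big(\|\mathbf f\|_2+\|T\mathbf f\|_2+[\e\mathbf f]+\|\mathbf t\|_{H^1}\big).
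\end{equation}

If $a$ is symmetric, so is $U$. The finite group generated by \eqref{sym} then acts isometrically on all these spaces and preserves $F$. We call its invariant elements symmetric.

\subsection{Estimates for the contraction}

Using \eqref{zb}, we view $\LL$ as a function $\LL(X,\beta,z)$. It is a polynomial in $z$, and it does not depend on $\beta$ outside the tubes. In the next lemma, $\nabla$ and $T$ act on $X$ only.

\begin{lemma}\label{Lstr}
For $|\beta|$ small and $\e|z|\leq1$,
\begin{equation}\label{S1}
|\nabla^sT^p\partial_\beta^k\partial_z^l\LL|\leq C\e^{l-2-s}\qquad(l\geq1).
\end{equation}
At $z=0$,
\begin{equation}\label{S2}
|T^p\partial_\beta^k\partial_z\LL|\leq Cg\quad(k\geq1),\qquad|T^p\partial_\beta^k\LL|\leq Cg^2\quad(k\geq2).
\end{equation}
\end{lemma}

\begin{proof}
The term $(|U|^2-1)\nabla_x\Theta$ does not depend on $z$ and contributes an affine function of $b$, so it can be ignored. The rest of $\e^2\LL$ is a polynomial in $\e z$. Its coefficients are smooth functions of $\beta$, $U$, $\e\nabla U$, $\e\kk$, $\e/\delta$ and of uniformly smooth quantities. Outside the tubes the gradient terms combine into $\frac12|\nabla U+\nabla\phi+i(U+\phi)A|^2$, so there is no singularity on the axis. Lemma \ref{LU} now gives \eqref{S1}.

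Where $2\rho\leq|y|\leq4\rho$, we have $|U|=1$ and $\nabla U$ is bounded, which gives \eqref{S2}. Where $|y|\leq2\rho$, we have $J=\mathrm{Id}$ and $m_b=m+\delta\operatorname{Re}b$. The round bracket in \eqref{Lag} is then independent of $\beta$, and its $z$-derivative at $0$ is $O(|\nabla U|+g_0)$. So it does not contribute to second derivatives in $\beta$, and it contributes $O(\delta|\nabla U|+\delta g_0)=O(g)$ to $\partial_\beta\partial_z\LL$. Finally, in this region,
\[ K|_{z=0}=\delta\partial_\theta U-\delta b'\cdot(\nabla_xU-iU\kk)=O(g),\qquad\partial_zK=O(1), \]
by \eqref{g0}. The same bounds hold after applying $T^p\partial_\beta^k$.
\end{proof}

For $\|Z\|_*$ small, differentiation under the integral sign defines $dF(Z)\in\HH'$. We write
\begin{equation}\label{exp}
dF(Z)=\ell_0+\QQ(Z,\cdot)+N(Z),\qquad\ell_0:=dF(0),\quad\QQ:=d^2F(0).
\end{equation}
The last term of \eqref{F} contributes $-\pi\|\operatorname{Re}b\|_2^2$ to $\QQ(Z,Z)$ and nothing to $N$. Lemma \ref{Lstr}, \eqref{kint} and \eqref{Mh} give
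\begin{equation}\label{Qb}
|\QQ(Z,W)|\leq C\|Z\|\|W\|,\qquad|\QQ(\tau_hZ,\tau_hW)-\QQ(Z,W)|\leq C|h|\|Z\|\|W\| .
\end{equation}

\begin{lemma}\label{LN}
In a ball of $\mathcal E_*$ centered at $0$, with radius independent of $\e$,
\[ \|N(Z)-N(W)\|_{**}\leq C(\|Z\|_*+\|W\|_*)\|Z-W\|_* . \]
\end{lemma}

\begin{proof}
Integrating along a segment, it suffices to bound $(d^2F(Z)-\QQ)(Z_1,\cdot)$ by $C\|Z\|_*\|Z_1\|_*$. Let $H$ be the Hessian of $\LL$ at $(\beta,z)$ minus its Hessian at $(0,0)$. This linear form has the representation \eqref{rep} with
\[ \mathbf f=H_{zz}z_1+H_{z\beta}\beta_1,\qquad\mathbf t=\int(H_{\beta z}z_1+H_{\beta\beta}\beta_1)\,m\,dy . \]
Put $\hat g:=g+|z|$. By Lemma \ref{Lstr}, the derivatives $\partial_z^3\LL$, $\partial_z^2\partial_\beta\LL$, $\partial_z\partial_\beta^2\LL$, $\partial_\beta^3\LL$ are respectively $O(\e)$, $O(1)$, $O(\hat g)$, $O(\hat g^2)$. The same holds for their derivatives along $T$. Hence
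\begin{align*}
|\mathbf f|&\leq C(|\beta|+\e|z|)|z_1|+C(g|\beta|+|z|)|\beta_1|,\\
|\mathbf t|&\leq C\int(g|\beta|+|z|)(|z_1|+\hat g|\beta_1|)\,dy,
\end{align*}
where $\beta,\beta_1$ only occur in the tubes. The quantities $|T\mathbf f|$ and $|\mathbf t'|$ obey the same bounds with $|z_1|+|Tz_1|$ and $|\beta_1|+|\beta_1'|$ in place of $|z_1|$ and $|\beta_1|$, plus respectively
\[ C(|\beta'|+\e|Tz|)|z_1|+C(\hat g|\beta'|+|Tz|)|\beta_1|\quad\text{and}\quad C\int(\hat g|\beta'|+|Tz|)(|z_1|+\hat g|\beta_1|)\,dy . \]
Each product contains at most one of $\beta',\beta_1',Tz,Tz_1$. We estimate that factor in $L^2$ with respect to $\theta$. We estimate the others uniformly in $\theta$, using \eqref{slice}, \eqref{kint} and the bounds on $\sup\e|z|$ and $\sup\e|z_1|$. This controls $\|\mathbf f\|_2+\|T\mathbf f\|_2+\|\mathbf t\|_{H^1}$.

Finally, $[\,\cdot\,]$ is an algebra norm and $\|\beta\|_{C^{1/2}}\leq C\|Z\|_*$. So \eqref{S1} gives $[\e\mathbf f]\leq C\|Z\|_*\|Z_1\|_*$.
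\end{proof}

\subsection{Estimate on the source term}

We first expand $K$. Setting $b=0$ but keeping $b'$ as an independent variable, we have $K=K^0+K^1+K^2$, where
\begin{align*}
K^0&=\delta\partial_\theta U,\\
K^1&=\delta\partial_\theta\phi+iU\delta\partial_\theta\psi-\kappa\,\delta b'\cdot\nabla_xU,\\
K^2&=i\phi\,\delta\partial_\theta\psi-\kappa\,\delta b'\cdot(\nabla_x\phi+iU\nabla_x\psi).
\end{align*}
By \eqref{g0}, $\|K^1/m\|_2\leq C\|Z\|$. Since $|K^0|\leq C\delta/\e$, outside the cores we have
\begin{equation}\label{K1}
K^1=U(\delta\partial_\theta\sigma+imA_\theta)+O(\delta|z|+g_0\,\delta|b'|).
\end{equation}
In the tubes we also use
\begin{equation}\label{Pi}
\Pi:=\delta T\psi-\delta b'\cdot\kk=mA_\theta+\delta a'\cdot\nabla_x\psi=mA_\theta+O(\delta|z|).
\end{equation}

\begin{lemma}\label{Lerr}
For all $Z\in\HH$,
\[ \Big|\ell_0(Z)-\pi\int_0^{2\pi}\mathcal F(a)\cdot b\,d\theta\Big|\leq C\delta^{1/4}\|Z\| . \]
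This is uniform for $a$ in a bounded set of $C^\infty$ with $|a_j-a_k|>20\rho$. It remains true if the $\kappa_j(x,\theta)$ are replaced by any uniformly smooth cutoffs supported in the tubes and equal to $1$ for $|y|\leq2\rho$.
\end{lemma}

\begin{proof}
Assume $\|Z\|=1$. The term of \eqref{Lag} containing $\mathbf p$ contributes $O(\e\delta^{-2})$. Indeed, $\|\phi\|_2+\|1-|U|^2\|_2\leq C\e$, $\|\nabla U\|_2\leq C/\delta$ and $\int(1-|U|^2)|\nabla_x\Theta|\,d\mu\leq C\e$. Four other terms remain.

\step{1}{Variation of the energy of the slices with respect to $\phi$.}
This is $\int B(\phi)\,d\mu$, with $B(\phi):=\langle\nabla_xU,\nabla_x\phi\rangle-\e^{-2}(1-|U|^2)\langle U,\phi\rangle$. For $|y|\leq\delta$, $U$ solves the planar vortex equation. Hence
\[ \int B(\chi_{\delta/2}\phi)\,d\mu=-\delta\iint\langle\partial_{x_1}U,\chi_{\delta/2}\phi\rangle\,dx\,d\theta=O(\e). \]
The rest of $\phi$ is $U\sigma_1$, with $\sigma_1$ real and vanishing where $|y|\leq\delta/2$. It satisfies $\|\sigma_1\|_2\leq C\e$ and $\|\nabla\sigma_1\|_2\leq C$. We have
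\[ B(U\sigma_1)=|U|\,\nabla_x|U|\cdot\nabla_x\sigma_1+\big(|\nabla_xU|^2-\e^{-2}(1-|U|^2)|U|^2\big)\sigma_1 . \]
On the support of $\sigma_1$ the two coefficients are $O(\e^2\delta^{-2})$ and $O(\delta^{-2})$ in $L^2$. The total contribution is $O(\e\delta^{-2})$.

\step{2}{Variation with respect to $\psi$.}
This is $\iint m|U|^2\nabla_x\Theta\cdot\nabla_x\psi\,dx\,d\theta$. Define $\mathbf r$ by
\begin{align*}
m|U|^2\nabla_x\Theta={}&nm\nabla_x[\Omega(\delta x)]+\nabla_x^\perp\Big[\chi_L\sum_j\log\frac{|x-a_j|}{|x|}\Big]\\
&+\sum_j\chi_\rho(y)\big(m(a_j)f_\e^2(y)-1\big)\frac{y^\perp}{|y|^2}+\mathbf r .
\end{align*}
The first three terms on the right are orthogonal to $\nabla_x\psi$ for $\psi\in C_c^\infty(\R^3)$. By density, the variation equals $\iint\mathbf r\cdot\nabla_x\psi\,dx\,d\theta$.

For $|x|\geq2L$, $\mathbf r=0$. For $L\leq|x|\leq2L$, \eqref{Om} gives $|\mathbf r|\leq C\delta^{1/4}/L$. For $|x|\leq L$, the first two terms add up to $\sum\nabla_x\arg(x-a_j)+O(\delta+\delta^{1/2}|x|^{-1/2})$. Therefore, in that region,
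\[ |\mathbf r|\leq C\Big(\delta+\delta^{1/2}|x|^{-1/2}+\sum_j\mathbf 1_{|x-a_j|\leq2\delta}+1-|U|^2\Big). \]
Thus $\|\mathbf r\|_2\leq C\delta^{1/4}$.

\step{3}{Variation of the energy of the slices and of the last term of \eqref{F} with respect to $b$.}
Let $e_x:=\frac12|\nabla_xU|^2+\frac1{4\e^2}(1-|U|^2)^2$ and $\Theta_0:=\sum\arg(x-a_j)$. Let $S:=\frac12|\nabla_x\Theta_0|^2\mathrm{Id}-\nabla_x\Theta_0\otimes\nabla_x\Theta_0$. In each slice the variation is
\[ \int\big(\delta Y_1e_x+m\,S:D_xY\big)dx-\pi\sum_j\big(\delta^{-1}+\operatorname{Re}a_j\big)\operatorname{Re}b_j . \]
Since $\int\kappa_je_x\,dx=\pi\delta^{-2}+O(1)$, the terms of order $\delta^{-1}$ cancel. The tensor $S$ is divergence free away from the points $a_j$. We integrate by parts down to small circles around them, on which $\nabla_x\Theta_0=y^\perp/|y|^2+\nabla h_j(a_j)+O(|y|)$. This gives
\[ \int S:D_xY\,dx=2\pi\sum_j\nabla h_j(a_j)^\perp\cdot b_j=-2\pi\sum_j\sum_{k\neq j}\frac{a_j-a_k}{|a_j-a_k|^2}\cdot b_j . \]
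This step contributes $\pi\int(\mathcal F(a)+a'')\cdot b\,d\theta+O(\delta)$.

\step{4}{Variation of the term containing $K$.}
The terms in which $b$ is not differentiated are $O(\delta)$. They either come from $m_b$, which gives a factor $\delta$, or from the region $|y|\geq2\rho$, where $K^0=O(\delta)$. What remains is $\iint m^{-1}\langle K^0,K^1\rangle\,dx\,d\theta$. By Lemma \ref{LU}, $\|K^0+i\delta(a'\cdot\kk)U\|_2\leq C\delta^{1/2}$. The field $\kk$ vanishes in the cores. So \eqref{K1}, \eqref{Pi}, \eqref{kint} and \eqref{g0} show that this integral equals, up to $O(\delta^{1/2})$,
\[ -\delta\iint(a'\cdot\kk)\,\Pi\,dy\,d\theta=\delta^2\iint(a''\cdot\kk)\,\psi\,dy\,d\theta+\delta^2\iint(a'\cdot\kk)(b'\cdot\kk)\,dy\,d\theta . \]
The field $\kk$ has zero mean on each circle centered at $y=0$. Poincar\'e's inequality on these circles shows that the first term on the right is $O(\delta^2)$. The matrix in \eqref{kint} is independent of $\theta$, so the second term equals $-(\pi+O(\delta^2))\int a''\cdot b\,d\theta$. Adding the four steps proves the lemma.
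\end{proof}

\begin{lemma}\label{Lsource}
If $a$ solves \eqref{fil}, then $\|\ell_0\|_{**}\leq C\delta^{1/8}$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lerr}, the map $h\mapsto\ell_0\circ\tau_h\in\HH'$ is $O(\delta^{1/4})$ on $[-1,1]$. By Lemma \ref{LU}, at $(\beta,z)=(0,0)$ the quantities $\|T^p\partial_z\LL\|_2$ and $\int|T^p\partial_\beta\LL|\,dy$ are $O(\delta^{-1})$. By \eqref{Mh}, every derivative of this map is therefore $O(\delta^{-1})$. Interpolation between the derivatives of order $0$ and $10$ bounds the first derivative by $C\delta^{9/40-1/10}=C\delta^{1/8}$.

For the last part of the norm, we subtract from $\ell_0$ the expressions
\[ \iint\big(B(\chi_{\delta/2}\phi)+\chi_{\delta/2}|U|^2\nabla_x\Theta\cdot\nabla_x\psi\big)\,dy\,d\theta=0, \]
one for each tube. This represents $\ell_0$ by a field $\mathbf f$. In $\e\mathbf f$, the coefficients $\e\nabla_xU$, $\e\langle iU,\nabla_xU\rangle$ and $(1-|U|^2)U$ now carry the factor $1-\sum_j\chi_{\delta/2}(x-a_j)/m$. This factor is $O(\delta)$ for $|y|\leq\delta/2$, and elsewhere the coefficients are $O(\e/\delta)$. All other terms contain a factor $\e K^0=O(\delta)$ or $\e/\delta$. The same bounds hold after applying $\e\nabla$, so $[\e\mathbf f]\leq C\delta$.
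\end{proof}

\section{Inversion of the linearized operator}\label{s3}

The goal of this section is the following result.

\begin{proposition}\label{Pinv}
Let $a$ be as in Theorem \ref{th2}. For every symmetric $\ell$ with $\|\ell\|_{**}<\infty$, there is a unique symmetric $Z\in\HH$ with $\QQ(Z,\cdot)=\ell$. It satisfies $\|Z\|_*\leq C\|\ell\|_{**}$.
\end{proposition}

\subsection{Oscillations of the filaments}

In the coordinates $(y,\theta)$ of a tube, all functions are $2\pi n!$-periodic in $\theta$. Let $P_s$ be the projection on the Fourier modes $e^{i\lambda\theta}$ with $|\lambda|\leq1/(\delta s)$. Let $b^{>M}$ be the part of $b$ with $|\lambda|>M$.

\begin{lemma}\label{LKel}
For $Z\in\HH$, $8\e\leq s\leq\rho$ and $M\geq1$,
\[ \delta\sqrt{\log(s/4\e)}\,\|P_sb'\|_2\leq C\|Z\|,\qquad\|b^{>M}\|_2\leq C(M^{-1}+\delta)\|Z\| . \]
\end{lemma}

\begin{proof}
Denote by a bar the mean over circles centered at $y=0$. By \eqref{Pi},
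\[ \delta b'\cdot\kk=\delta T(\psi-\bar\psi)-(\Pi-\bar\Pi). \]
Apply $P_s$ and take the $L^2$ norm over $\{|y|\leq s\}$. On this set,
\[ \|\delta TP_s(\psi-\bar\psi)\|_{L^2}\leq s^{-1}\|\psi-\bar\psi\|_{L^2}\leq\|\nabla_x\psi\|_{L^2}. \]
This proves the first inequality. For $s=\delta$ it reads $\|P_\delta b'\|_2\leq C\|Z\|$. Moreover $\|(1-P_\delta)b\|_2\leq\delta^2\|b'\|_2\leq\delta\|Z\|$. The second inequality follows.
\end{proof}

\subsection{Coercivity up to the displacement}

The second variation of the energy of a slice has density
\[ q_U:=|\nabla_x\phi+iU\nabla_x\psi|^2+2\langle\nabla_xU,i\phi\nabla_x\psi\rangle+\e^{-2}\big(2\langle U,\phi\rangle^2-(1-|U|^2)|\phi|^2\big). \]
For one planar vortex, we use the same formula and \eqref{split} with $\e=1$ and $U=V$.

\begin{lemma}\label{Lone}
There exist $S_0,C>0$ such that, if $S\geq S_0$ and $\Phi\in H^1(B(0,S))$ satisfies $\int\Phi\chi_{1/2}=0$, then
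\[ \int_{B(0,S)}\big(|\phi|^2+|\nabla\phi|^2+|\nabla\psi|^2\big)\leq C\int_{B(0,S)}q_V . \]
\end{lemma}

The proof is given in Appendix \ref{App}.

\begin{lemma}\label{LGar}
For all $Z\in\HH$, we have $\|Z\|^2\leq C\QQ(Z,Z)+C\|b\|_2^2$.
\end{lemma}

\begin{proof}
By \eqref{S2}, the terms of $\QQ$ containing an undifferentiated $b$ are $O(\|b\|_2\|Z\|)$. The remaining terms that come from $\mathbf p$ are $O(\e\delta^{-1}\|Z\|^2)$. Hence
\begin{equation}\label{Qexp}
\QQ(Z,Z)=\int q_U\,d\mu+\int\frac{|K^1|^2+2\langle K^0,K^2\rangle}{m^2}\,d\mu+O(\|b\|_2\|Z\|)+o(1)\|Z\|^2 .
\end{equation}

\step{1}{The term $q_U$.}
For $|y|\leq\rho$, we have $U=e^{i\tilde h}V(y/\e)$ with $\nabla_x\tilde h$ bounded. Removing the factor $e^{i\tilde h}$ from $U$ and $\Phi$ preserves $\psi$ and \eqref{orth}, and it changes $q_U$ by $O(\e|z|^2)$. Replacing $m$ by $1$ costs $O(\delta|z|^2)$. After rescaling, Lemma \ref{Lone} applies with $S=\rho/\e$. Outside these discs,
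\[ q_U=|\nabla_x\sigma|^2+|\nabla_x\psi|^2+2\e^{-2}\sigma^2+O(\e|z|^2). \]
Consequently,
\begin{equation}\label{G1}
\|\phi/\e\|_2^2+\|\nabla_x\phi\|_2^2+\|\nabla_x\psi\|_2^2\leq C\int q_U\,d\mu+C\delta\|Z\|^2 .
\end{equation}

\step{2}{The term $|K^1|^2$.}
In a core, let $\tilde\Phi:=e^{-i\tilde h}\Phi$. Since $\tilde h$ depends only on $\theta$ there,
\[ e^{-i\tilde h}K^1=\delta T\tilde\Phi-\delta b'\cdot\nabla[V(y/\e)]+O(\delta|z|). \]
By \eqref{orth}, $\int\zeta\,T\tilde\Phi\,dy=0$. We integrate against $\zeta$ and use \eqref{k0}. This bounds $\delta|b'|$ by $C\|K^1\|_{L^2(|y|\leq2\e)}+C\delta\|z\|_{L^2(|y|\leq2\e)}$. The same bound follows for $\|\delta T\tilde\Phi\|_{L^2(|y|\leq2\e)}$.

The map $\tilde\Phi\mapsto(e^{-i\tilde h}\phi,\psi)$ is uniformly bounded on $L^2(|y|\leq2\e)$ and commutes with $T$. So this bound also holds for $\delta\partial_\theta\phi$ and $\delta\partial_\theta\psi=mA_\theta$ in the core. Outside the cores we take the real and imaginary parts of $K^1/U$ in \eqref{K1}. Altogether,
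\begin{equation}\label{G2}
\|\delta b'\|_2+\|m^{-1}\delta\partial_\theta\phi\|_2+\|A_\theta\|_2\leq C\|K^1/m\|_2+C\delta\|Z\| .
\end{equation}

\step{3}{The term $\langle K^0,K^2\rangle$ contributes $o(1)\|Z\|^2$.}
Recall that $\delta\partial_\theta\psi=mA_\theta+\delta b'\cdot\kk$. Since $\e|K^0|\leq C\delta$ and $\e|K^0||\kk|\leq C\delta g_0$, the first term of $K^2$ contributes $O(\delta)\|Z\|^2$.

In the second term we write $K^0=-i\delta(a'\cdot\kk)U+O(\delta g_0)$. On the support of $\kk$ we have $\langle iU,\nabla_x\phi\rangle=|U|^2\sigma\nabla_x\Theta$, so $|\kk||\langle iU,\nabla_x\phi\rangle|\leq Cg_0|z|$. Up to $O(\delta)\|Z\|^2$, we are left with
\[ \mathcal B:=\delta^2\int a'\cdot I\,b'\,d\theta,\qquad I(\theta):=\int\kk\otimes\nabla_x\psi\,dy . \]
By \eqref{kint}, $\|\delta I\|_2\leq C\|Z\|$. This alone does not make $\mathcal B$ small, so we separate frequencies. Take $s:=\e/\delta$. By Lemma \ref{LKel}, $P_sb$ contributes at most $C|\log\delta|^{-1/2}\|Z\|^2$.

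For $\tilde b:=(1-P_s)b$ we have $\|\tilde b\|_2\leq\delta s\|b'\|_2\leq s\|Z\|$. Split $I=I_{\rm in}+I_{\rm out}$ according to $\kk=\chi_s\kk+\kk_{\rm out}$. Since $\|I_{\rm in}\|_2\leq C|\log\delta|^{1/2}\|Z\|$, this part contributes at most $C\delta|\log\delta|^{1/2}\|Z\|^2$. For the other part, an integration by parts in $y$ gives
\[ \delta I_{\rm out}'=-\int D\kk_{\rm out}\,(\Pi+\delta b'\cdot\kk)\,dy . \]
Both $\|D\kk_{\rm out}\|_{L^2(dy)}$ and $\int|D\kk_{\rm out}||\kk|\,dy$ are $O(1/s)$. Hence $\|\delta I'_{\rm out}\|_2\leq C\|Z\|/s$. Integrating by parts in $\theta$,
\[ \Big|\delta^2\int a'\cdot I_{\rm out}\tilde b'\,d\theta\Big|\leq C\delta\|\tilde b\|_2\big(\|\delta I_{\rm out}\|_2+\|\delta I_{\rm out}'\|_2\big)\leq C\delta\|Z\|^2 . \]
This completes the step. The lemma now follows from \eqref{Qexp}, \eqref{G1} and \eqref{G2}.
\end{proof}

\subsection{The linearized filament system}

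\begin{lemma}\label{Ljac}
For each smooth variation $\hat b$ there is $\hat Z\in\HH$, bounded independently of $\e$, such that
\[ \QQ(\hat Z,Z)=\pi\int_0^{2\pi}\mathcal F'(a)\hat b\cdot b\,d\theta+o(1)\|Z\|\qquad\text{uniformly for }Z\in\HH . \]
\end{lemma}

\begin{proof}
For small $t$, let $U_t$, $\Theta_t$ and $F_t$ be the objects associated with the braid $a+t\hat b$, where $F_t$ is defined with the cutoffs $\kappa_j\circ\Xi_{t\hat b}^{-1}$. The map $\Xi_{t\hat b}$ is a translation on each disc $|y|\leq2\rho$, and $|U|=1$ elsewhere. Hence
\[ U_t\circ\Xi_{t\hat b}=Ue^{i\psi_t},\qquad\psi_t:=\Theta_t\circ\Xi_{t\hat b}-\Theta . \]
The function $\psi_t$ is smooth, supported in $|x|\leq2L$, and independent of $y$ for $|y|\leq\delta$. By \eqref{Theta},
\[ |\partial_t^kT^p\nabla\psi_t|\leq C(1+|x|)^{-2},\qquad|\partial_t\nabla^2\psi_t|\leq C/\delta . \]
The pair $Z_t:=(t\hat b,iU\psi_t)$ has $\phi=0$ and $\psi=\psi_t$. With \eqref{kint}, we obtain $\|Z_t\|_*\leq C|t|$ and $\|Z_t-t\hat Z\|\leq Ct^2$, where $\hat Z:=\partial_tZ_t|_{t=0}$.

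Given $Z=(b,\Phi)$, put $\tilde Z:=(b,(e^{i\psi_t}\Phi)\circ\Xi_{t\hat b}^{-1})$. This pair is admissible for the braid $a+t\hat b$, and its norm is at most $C\|Z\|$. The choice of cutoffs ensures that $Z_t+Z$ and $\tilde Z$ describe the same function in \eqref{chart}, and that $F(Z_t+Z)=F_t(\tilde Z)$. Lemma \ref{Lerr} for $F_t$ thus gives
\[ dF(Z_t)(Z)=\pi\int\mathcal F(a+t\hat b)\cdot b\,d\theta+O(\delta^{1/4})\|Z\| . \]
We subtract the same formula at $t=0$, and use \eqref{exp}, \eqref{Qb} and Lemma \ref{LN}. This yields the stated identity with an error $O(|t|+\delta^{1/4}/|t|)\|Z\|$. Take $t=\delta^{1/8}$.
\end{proof}

\subsection{Proof of Proposition \ref{Pinv}}

\step{1}{Inversion in $\HH$.}
We claim that $\|Z\|\leq C\|\QQ(Z,\cdot)\|_{\HH'}$ for symmetric $Z$. Otherwise there are $\e_k\to0$ and symmetric $Z_k$ with $\|Z_k\|=1$ and $\|\QQ(Z_k,\cdot)\|_{\HH'}\to0$. By Lemma \ref{LKel}, a subsequence of the corresponding variations converges in $L^2$ to a symmetric $b$. By Lemma \ref{Ljac}, $\int\mathcal F'(a)\hat b\cdot b=0$ for all smooth $\hat b$. The operator $\mathcal F'(a)$ is formally self-adjoint, so $\mathcal F'(a)b=0$, and $b=0$ by nondegeneracy. Lemma \ref{LGar} then gives $\|Z_k\|\to0$, a contradiction.

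The bilinear form $\QQ$ is bounded, self-adjoint and invariant under the group. The claim therefore gives existence, uniqueness and $\|Z\|\leq C\|\ell\|_{\HH'}$.

\step{2}{Differentiation along $T$.}
Let $W:=\tau_hZ-Z$. By \eqref{Qb},
\[ \QQ(W,W)=\ell(\tau_{-h}W)-\ell(W)+O(|h|\|Z\|\|W\|)\leq C|h|\|\ell\|_{**}\|W\| . \]
Lemma \ref{LKel}, applied to $W$, gives $\|b(\cdot+h)-b\|_2\leq M|h|\|b\|_2+C(M^{-1}+\delta)\|W\|$. We fix $M$ large and apply Lemma \ref{LGar} to $W$. This gives $\|W\|\leq C|h|\|\ell\|_{**}$. By \eqref{Mh},
\begin{equation}\label{D}
D:=\|Z\|+\|\beta'\|_2+\|Tz\|_2\leq C\|\ell\|_{**}.
\end{equation}

\step{3}{For every ball $B$ of radius $20\e$, we have $\e^{-3}\int_B|\e z|^2\,dX\leq CD^2$.}
For almost every $X$,
\[ |z(X)|^2\leq C\int_0^1(|z|^2+|Tz|^2)(\tau_hX)\,dh . \]
An orbit spends a time at most $C\e\delta$ in $B$ during an interval of length $1$. Indeed, if $m\geq1/8$ on $B$, then $\theta$ varies by $O(\e\delta)$ on $B$. Otherwise $m\leq1/4$ on $B$, and the orbits meeting $B$ rise at speed $1/\delta$. Integrating over $B$ and changing variables gives $\int_B|z|^2d\mu\leq C\e\delta D^2$. This is the claim, since $d\mu=\delta\,dX$.

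\step{4}{Pointwise estimates.}
Choose $\mathbf f$ representing $\ell$ with $[\e\mathbf f]\leq2\|\ell\|_{**}$. For compactly supported test pairs $(0,\dot\Phi)$, the equation is
\begin{equation}\label{weak}
\int\partial_z^2\LL\,(\e z,\e\dot z)\,dX=\int\big(\e\mathbf f-\e\,\partial_z\partial_\beta\LL\,\beta\big)\cdot\e\dot z\,dX ,
\end{equation}
with the derivatives of $\LL$ taken at $(0,0)$. We work in the variable $X/\e$, in which all coefficients are uniformly smooth by \eqref{S1}. Let $B_1\subset B_2\subset B_{20}$ be concentric balls in this variable, with the indicated radii.

Call \emph{core average} a function of the form $\e^{-2}\int_{|y|\leq2\e}\varrho\cdot\e z\,dy$, with $\varrho$ and $T\varrho$ bounded. By Cauchy-Schwarz, its norm in $H^1(d\theta)$ is at most $CD$, and hence so is its $C^{1/2}$ norm. The function $\e\delta\alpha_j'$ is a core average, because $\psi=\alpha_j$ for $|y|\leq\e$.

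Normalize $\psi$ to have mean zero on $B_{20}$. Step 3 and Poincar\'e's inequality bound $\|\psi\|_{H^1(B_{20})}$ and $\|\Phi\|_{H^1(B_2)}$ by $CD$. If $B_2$ meets the $j$-th core, then $\alpha_j$ is also $O(D)$ in $C^{1,1/2}(B_2)$.

For $w\in C_c^\infty(B_2)$, we test \eqref{weak} with $\dot\Phi:=w-\sum_j\zeta\int w\zeta\,dy/\int\zeta^2dy$. The only term of $\partial_z^2\LL$ that is a product of two gradients is $\langle\nabla\phi+iUA,\nabla\dot\phi+iU\nabla\dot\psi\rangle$. Moreover $\nabla\phi+iU\nabla\psi=\nabla\Phi-i\psi\nabla U$. By \eqref{split}, $\phi$ and $\psi$ are pointwise linear functions of $\Phi$ and the $\alpha_j$, with smooth coefficients.

The terms that contain an average of $w$ or $\nabla w$ over a core can be rewritten by Fubini's theorem. They become integrals of $w$ or $\nabla w$ against smooth multiples of $\beta$, of core averages, or of the same averages of $\e\mathbf f$. We obtain, in $B_2$, a system
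\[ -\Delta\Phi+E_1\nabla\Phi+E_0\Phi=R_0+\operatorname{div}R_1 . \]
Here $E_0,E_1$ are uniformly smooth real matrices, and $\|R_0\|_{C^{1/2}}+\|R_1\|_{C^{1/2}}\leq C(D+[\e\mathbf f])$. The interior Schauder estimate in divergence form gives
\[ \|\Phi\|_{C^{1,1/2}(B_1)}\leq C\big(\|\Phi\|_{H^1(B_2)}+\|R_0\|_{C^{1/2}}+\|R_1\|_{C^{1/2}}\big). \]
Returning to \eqref{split} and \eqref{zb}, we get $[\e z]\leq C\|\ell\|_{**}$. Together with \eqref{D}, this proves the proposition.\qed

\section{Construction and properties of the travelling wave}\label{s4}

Let $a$ be as in Theorem \ref{th2}. By Lemma \ref{LN}, Lemma \ref{Lsource} and Proposition \ref{Pinv}, the map $Z\mapsto-\QQ^{-1}(\ell_0+N(Z))$ is a contraction on a ball of radius $C\delta^{1/8}$ in the symmetric subspace of $\mathcal E_*$. Its fixed point satisfies
\begin{equation}\label{fix}
dF(Z)=0\ \text{ in }\HH',\qquad\|Z\|_*\leq C\delta^{1/8}.
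\end{equation}
Set $u:=u_Z$, which is of class $C^1$, and $\zeta_j:=\zeta(x-a_j-b_j)$.

\subsection{Cancellation of the Lagrange multipliers}

\begin{lemma}
The function $u$ is a smooth solution of \eqref{eq}.
\end{lemma}

\begin{proof}
\step{1}{Variations of $\Phi$.}
Let $w\in C^1_c(\R^3)$ satisfy $\int w\zeta_j\,dx=0$ for all $j,\theta$. By \eqref{chart}, a variation $(0,\dot\Phi)$ produces the variation $w$ of $u$ if
\[ \dot\Phi+i\phi\,\dot\psi=e^{-i\psi}\,w\circ\Xi_b . \]
The right-hand side satisfies \eqref{orth}. The operator $\dot\Phi\mapsto i\phi\dot\psi$ takes values in the functions satisfying \eqref{orth}, because $\int\phi\zeta\,dy=0$ and $\dot\psi$ is independent of $y$ on the support of $\zeta$. Consider functions supported in a fixed large ball, with the norm $\sup|\cdot|+\e\sup|\nabla\cdot|$. On this space the operator has norm $O(\delta^{1/8})$, by \eqref{fix}. So $\dot\Phi$ exists. By Lemma \ref{Laction} and \eqref{fix}, $\int\langle\mathrm{TW}(u),w\rangle\,d\mu=0$ in the weak sense.

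It follows that $m\,\mathrm{TW}(u)=\sum_j\Lambda_j(\theta)\zeta_j$, where $\Lambda_j$ is found by testing with functions $\lambda(\theta)\zeta_j$. In the weak formulation, the coefficient of $\lambda$ is continuous. The coefficient of $\lambda'$ is $\delta\int m_b^{-1}e^{i\psi}K\zeta\,dy$, which is in $H^1(d\theta)$ since $Z\in\mathcal E_*$. Hence $\Lambda_j\in L^2$, and $u\in H^2_{\rm loc}$.

\step{2}{Variations of $b$.}
Let $\dot b$ be smooth and $\dot Y:=(\sum\kappa_j\dot b_j)\circ\Xi_b^{-1}$. Replacing $b$ by $b+t\dot b$ replaces $u$ by $u\circ(\mathrm{id}+t\dot Y)^{-1}$. Since $u\in H^2_{\rm loc}$ and $\dot Y\in C^1_c$, this path is differentiable in $H^1_{\rm loc}$ at $t=0$, with derivative $-\dot Y\cdot\nabla_xu$. By Lemma \ref{Laction} and \eqref{fix},
\[ \sum_j\int\Big\langle\Lambda_j,\int\zeta_j\,\dot b_j\cdot\nabla_xu\,dx\Big\rangle d\theta=0 . \]
By \eqref{k0} and \eqref{fix}, the inner integral equals $\e k_0e^{i(\alpha_j+\tilde h)}(\dot b_j+O(\delta^{1/8}|\dot b_j|))$. This is an invertible linear function of $\dot b_j$. Since $\dot b$ is arbitrary, $\Lambda_j=0$. Smoothness follows by elliptic regularity.
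\end{proof}

\subsection{Zero set, behaviour at infinity and energy}

By \eqref{fix}, $|\phi|+\e|\nabla\phi|\leq C\delta^{1/8}$. Outside the discs $|y|\leq\e$ we have $|U|\geq f(1)$, so $U+\phi$ does not vanish there. The map $V$ is a diffeomorphism from the closed unit disc onto its image. Therefore $U+\phi$ has exactly one zero in each disc $|y|\leq\e$, and its differential in $y$ is invertible at that zero. By the implicit function theorem, the zeros of $u$ form a closed braid $a^c$ with $|a^c_j-a_j-b_j|\leq\e$. With \eqref{slice}, this gives $\|a^c-a\|_{L^\infty}\leq C\delta^{1/8}$.

The functions $\phi$ and $\psi$ are Lipschitz, $\phi\in L^2$ and $\nabla\psi\in L^2$. We choose the additive constant so that $\psi\in L^6(\R^3)$. Then $\phi$ and $\psi$ tend to $0$ at infinity, and $u\to1$.

Finally, the proof of Lemma \ref{LU} gives $\frac12\|\nabla U\|_2^2=2\pi^2n\delta^{-2}+O(|\log\delta|)$. By the formulas for $G$ and $K$ and by \eqref{fix},
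\[ \int\Big(\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\e^2}\Big)d\mu=(2\pi^2n+o(1))\,\delta^{-2}. \]
The energy of $Q_c:=u(\e\,\cdot)$ is this quantity divided by $\e\delta=c\delta^2$. Since $\delta^{-2}\sim|\log c|$, the proof of Theorem \ref{th2} is complete.

\section{Nondegenerate torus braids}\label{s5}

Theorem \ref{th1} follows from Theorem \ref{th2} and the next proposition, after a reflection in $X_2$ if needed to fix the chirality.

\begin{proposition}\label{Ptorus}
For $q>n\geq2$, system \eqref{fil} has a symmetric nondegenerate solution that is isotopic, through closed braids, to the torus braid $(e^{i(q\theta+2\pi j)/n})_j$.
\end{proposition}

Let $\nu:=n/q<1$. We look for $a_j(\theta)=\nu\,\gamma((q\theta+2\pi j)/n)$, where $\gamma=\gamma_1+i\gamma_2$ is $2\pi$-periodic. Put $\Delta_kp(t):=p(t+2\pi k/n)-p(t)$. Then \eqref{fil} is the Euler-Lagrange equation of
\[ \mathcal I(\gamma):=\int_0^{2\pi}\Big(\frac12|\gamma'|^2-\frac{\nu^2}2\gamma_1^2-\sum_{k=1}^{n-1}\log|\Delta_k\gamma|\Big)dt . \]
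The braid is symmetric if $\gamma_1$ is even and $\gamma_2$ is odd. Its symmetric variations correspond to the $2\pi$-periodic functions $p_1+ip_2$ with $p_1$ even and $p_2$ odd.

This is a choreography problem with an anisotropic term. See \cite{BT} for isotropic problems, where the minimizers are regular polygons, and \cite{Yu} for the use of monotone coordinates to control the topology. The rearrangement below also gives information on the second variation.

\subsection{A minimizer without collisions}

For $t,t'\in\R$, let $\mathcal J(t,t')\subset[0,\pi]$ be the interval whose endpoints are the distances from $t$ and $t'$ to $2\pi\mathbb Z$. If $p$ is even and $2\pi$-periodic, then
\begin{equation}\label{diff}
p(t)-p(t')=\pm\int_{\mathcal J(t,t')}p' .
\end{equation}
For even $p,\tilde p\in H^1$, let $p\oplus\tilde p$ be the even function of mean zero whose derivative on $(0,\pi)$ is $-(p'^2+\tilde p'^2)^{1/2}$. Minkowski's inequality gives
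\begin{equation}\label{Mink}
|(p\oplus\tilde p)(t)-(p\oplus\tilde p)(t')|^2\geq|p(t)-p(t')|^2+|\tilde p(t)-\tilde p(t')|^2 .
\end{equation}
If $p,\tilde p$ have mean zero, integrating in $t,t'$ gives $\int(p\oplus\tilde p)^2\geq\int(p^2+\tilde p^2)$. Call $p$ \emph{antiperiodic} if $p(t+\pi)=-p(t)$. If each of $p,\tilde p$ is $\pi$-periodic or antiperiodic, then $p'^2+\tilde p'^2$ is even about $\pi/2$. In that case $p\oplus\tilde p$ is antiperiodic.

Let $\mathcal S$ be the space of antiperiodic $\gamma\in H^1$ with $\gamma_1$ even and $\gamma_2$ odd. For such $\gamma$, the function $\gamma_2(\cdot+\pi/2)$ is even. Since $\nu<1$, $\mathcal I$ is coercive on $\mathcal S$. It is weakly lower semicontinuous by Fatou's lemma, and it is finite at $e^{it}$. So it has a minimizer $\gamma$. Applying $p\mapsto p\oplus0$, we may assume that
\begin{equation}\label{mono}
\gamma_1\text{ and }\gamma_2(\cdot+\pi/2)\text{ are nonincreasing on }[0,\pi].
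\end{equation}
Set $w_k:=|\Delta_k\gamma|^{-2}$ and
\[ R(p):=\int_0^{2\pi}\Big(p'^2-\sum_kw_k(\Delta_kp)^2\Big)dt . \]

\begin{lemma}\label{Lpos}
The functions $\Delta_k\gamma$ do not vanish, and $\gamma$ is a smooth critical point of $\mathcal I$. Moreover,
\begin{equation}\label{pos}
R(p)\geq\nu^2\!\int p^2\ \text{ if $p$ is even with mean zero},\qquad R(p)\geq0\ \text{ if $p$ is even about $\pi/2$}.
\end{equation}
Among functions of mean zero, equality holds exactly for the multiples of $\gamma_1$ and of $\gamma_2$, respectively.
\end{lemma}

\begin{proof}
\step{1}{The inequalities.}
Let $p$ be even, of mean zero, and $\pi$-periodic or antiperiodic. We compare $\gamma$ with $(\gamma_1\oplus\sqrt s\,p)+i\gamma_2\in\mathcal S$. By \eqref{Mink},
\[ \sum_k\int\log\big(1+s\,w_k(\Delta_kp)^2\big)\leq s\int(p'^2-\nu^2p^2). \]
Dividing by $s$ and letting $s\to0$ gives the first inequality for such $p$, by Fatou's lemma. The second is obtained in the same way from $\gamma_2(\cdot+\pi/2)$.

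Taking $p=\cos$ and $p=\sin$ shows that $w_k\in L^1$. If $\Delta_k\gamma(t_0)=0$, then $|\Delta_k\gamma(t)|^2\leq C|t-t_0|$, because $\gamma\in H^1$. This contradicts $w_k\in L^1$, so there is no collision. The symmetries defining $\mathcal S$ preserve $\mathcal I$, so $\gamma$ is a critical point, and it is smooth.

The $w_k$ are $\pi$-periodic. The $\pi$-periodic and antiperiodic parts of a function are therefore orthogonal for $R$, and \eqref{pos} follows in general.

\step{2}{The cases of equality.}
Both $\Delta_1\gamma_1$ and $\Delta_1\gamma_2$ have mean zero, so each vanishes somewhere. They never vanish together, so neither $\gamma_1$ nor $\gamma_2$ is zero. By the Euler-Lagrange equation, they give equality in \eqref{pos}.

By \eqref{diff}, each of the two nonnegative forms in \eqref{pos} can be written
\[ 2\int_0^\pi v^2-\int_0^\pi\!\!\int_0^\pi\mathcal K(t,t')v(t)v(t')\,dt\,dt', \]
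where $v=p'$, respectively $v=p'(\cdot+\pi/2)$, is an arbitrary element of $L^2(0,\pi)$. The kernel $\mathcal K$ is bounded, symmetric and nonnegative. For $0<t<\pi$, the rotation by $2\pi/n$ of the arc $(-t,t)$ is not contained in $[-t,t]$. Hence $\mathcal J(s,s+2\pi/n)$ contains a fixed neighbourhood of $t$ for an open set of $s$. So $\mathcal K$ has a positive lower bound near $(t,t)$.

If $v$ is in the kernel of the form, so is $|v|$, and hence so are $v_+$ and $v_-$. They satisfy $2v_\pm=\mathcal Kv_\pm$. Each is therefore positive near every point of its support. So each is either zero or positive almost everywhere on $(0,\pi)$. Thus every nonzero element of the kernel has a strict sign. Two such functions cannot be orthogonal, so the kernel has dimension one.
\end{proof}

One class of symmetric variations is not covered by \eqref{pos}.

\begin{lemma}\label{Lodd}
If $p\in H^1$ is odd, $\pi$-periodic and not zero, then $R(p)>0$.
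\end{lemma}

\begin{proof}
We have $p(0)=p(\pi/2)=0$. Let $t_0\in(0,\pi/2)$ maximize $|p|$. On $[0,\pi/2]$, define
\[ p_1(t):=\int_{\max(t,t_0)}^{\pi/2}|p'|,\qquad p_2(t):=\int_0^{\min(t,t_0)}|p'| . \]
Since $p_1(\pi/2)=p_2(0)=0$, the function $p_1+ip_2$ extends to an element of $\mathcal S$. We have $p_1'^2+p_2'^2=p'^2$, and $p_1,p_2\geq|p|$ on $[0,\pi/2]$. We claim that
\[ |p(t)-p(t')|\leq\max_{l=1,2}|p_l(t)-p_l(t')|\qquad\text{for all }t,t' . \]
By symmetry we may take $t\in[0,\pi/2]$ and $t'\in\{s,-s,\pi-s,\pi+s\}$ with $s\in[0,\pi/2]$. In the last three cases, one of the differences on the right equals $p_l(t)+p_l(s)\geq|p(t)|+|p(s)|$.

Now let $t'=s$. If $t$ and $s$ are on the same side of $t_0$, the claim is immediate. If $t<t_0<s$, the numbers $p(t_0)-p(t)$ and $p(t_0)-p(s)$ have the same sign. So $|p(t)-p(s)|$ is at most the larger of their moduli. These are bounded by $p_2(s)-p_2(t)$ and $p_1(t)-p_1(s)$, respectively. The case $s<t_0<t$ is the same.

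The claim and \eqref{pos} give $R(p)\geq R(p_1)+R(p_2)\geq\nu^2\int p_1^2>0$.
\end{proof}

\subsection{Proof of Proposition \ref{Ptorus}}

Let $p=p_1+ip_2$, with $p_1$ even and $p_2$ odd, be in the kernel of $\mathcal I''(\gamma)$. Testing against the constant $1$ gives $\int p_1=0$. Testing against $p$ gives
\[ 0=\Big(R(p_1)-\nu^2\!\int p_1^2\Big)+R(p_2^{\rm anti})+R(p_2^{\rm per})+2\sum_k\int w_k^2\,(\Delta_k\gamma\cdot\Delta_kp)^2 . \]
Here $p_2^{\rm anti}$ and $p_2^{\rm per}$ are the antiperiodic and $\pi$-periodic parts of $p_2$. The first is even about $\pi/2$. By Lemmas \ref{Lpos} and \ref{Lodd}, all four terms are nonnegative, so they all vanish.

It follows that $p=\lambda_1\gamma_1+i\lambda_2\gamma_2$ with $\lambda_1,\lambda_2\in\R$, and that $\lambda_1(\Delta_1\gamma_1)^2+\lambda_2(\Delta_1\gamma_2)^2\equiv0$. Evaluating at a zero of $\Delta_1\gamma_1$ and at a zero of $\Delta_1\gamma_2$ gives $\lambda_1=\lambda_2=0$. The solution is nondegenerate.

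Finally, \eqref{mono} implies $\Delta_k\gamma\cdot\Delta_ke^{it}\geq0$. For $0\leq s\leq1$ we thus have
\[ |\Delta_k((1-s)\gamma+se^{it})|^2\geq(1-s)^2|\Delta_k\gamma|^2+s^2|e^{2\pi ik/n}-1|^2>0 . \]
This is the required isotopy. The proofs of Proposition \ref{Ptorus} and Theorem \ref{th1} are complete.\qed

\appendix
\section{Proof of Lemma \ref{Lone}}\label{App}

Related coercivity estimates in the whole plane can be found in \cite{GPS}. We only use the following result.

\begin{theorem}[\cite{DFK}]\label{TDFK}
Let $H_V$ be the space of functions $\Phi$ on $\R^2$ such that
\[ \int|\nabla\Phi|^2+(1-|V|^2)|\Phi|^2+\langle V,\Phi\rangle^2<\infty . \]
The quadratic form of $L_V\Phi:=-\Delta\Phi-(1-|V|^2)\Phi+2\langle V,\Phi\rangle V$ is nonnegative on $H_V$. The solutions of $L_V\Phi=0$ in $H_V$ are the real linear combinations of $\partial_1V$ and $\partial_2V$.
\end{theorem}

Put $\mathcal N:=|\phi|^2+|\nabla\phi|^2+|\nabla\psi|^2$. For $|y|\geq2$,
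\[ q_V=|\nabla\sigma|^2+|\nabla\psi|^2+2\sigma^2+O(\mathcal N/|y|). \]
So there is $S_1>2$ such that $q_V\geq\mathcal N/4$ for $|y|\geq S_1$.

Suppose that the lemma fails. Then there are $S_k\to\infty$ and $\Phi_k$ satisfying the orthogonality condition, with $\int_{B(0,S_k)}\mathcal N=1$ and $\limsup\int_{B(0,S_k)}q_V\leq0$. Subtracting a multiple of $iV$, we may assume that $\alpha=0$, so that $\psi_k=0$ on the unit disc. A subsequence then converges weakly in $H^1_{\rm loc}$ to some $\Phi$, with $\int_{\R^2}\mathcal N\leq1$, $\int\Phi\chi_{1/2}=0$ and $\alpha=0$.

The density $q_V$ equals $|\nabla\Phi|^2$ plus terms containing at most one derivative. Its integral over a fixed disc is therefore weakly lower semicontinuous. Since $q_V\geq0$ for $|y|\geq S_1$, the limit satisfies $\int_{\R^2}q_V\leq0$.

\step{1}{We have $\Phi=0$.}
The form $\int q_V$ is defined and continuous on all pairs $(\phi,\psi)$ with $\phi\in H^1$ and $\nabla\psi\in L^2$, whether or not they come from \eqref{split}. Smooth compactly supported pairs are dense for this seminorm. For such a pair, the form is the second derivative of the energy along $(V+t\phi)e^{it\psi}$. Since $V$ is a critical point, it equals the quadratic form of $L_V$ at $\phi+iV\psi$. By Theorem \ref{TDFK}, the form is nonnegative on all pairs. The limit pair is thus in its kernel.

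Testing with $(\dot\phi,0)$ gives $L_V\Phi=0$. Let $\bar\psi(s)$ be the mean of $\psi$ on the circle $|y|=s$. Testing with $(0,\dot\psi)$, where $\dot\psi$ is radial and supported in $|y|>2$, shows that $sf^2(s)\bar\psi'(s)$ is constant for $s>2$. Since $\nabla\psi\in L^2$, this constant is zero. So $\bar\psi$ equals a constant $\psi_\infty$ for $s>2$.

Poincar\'e's inequality on circles now gives $\int_{|y|>2}|\psi-\psi_\infty|^2|y|^{-2}<\infty$. Hence $\Phi-i\psi_\infty V\in H_V$. By Theorem \ref{TDFK}, $\Phi=i\psi_\infty V+\xi\cdot\nabla V$ for some $\xi\in\R^2$. The orthogonality condition and \eqref{k0} give $\xi=0$. Then $\alpha=0$ gives $\psi_\infty=0$.

\step{2}{Conclusion.}
We now know that $\Phi_k\to0$ in $L^2_{\rm loc}$. Along the sequence,
\[ \int_{B(0,S_1)}q_V=\int_{B(0,S_1)}|\nabla\Phi_k|^2+o(1)\geq\frac1C\int_{B(0,S_1)}\mathcal N+o(1). \]
Adding the region $S_1\leq|y|\leq S_k$ gives $\liminf\int_{B(0,S_k)}q_V>0$, a contradiction.\qed

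\end{document}
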